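\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Diff}{\operatorname{Diff}}

\title{The Euler class of amenable actions via Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated solvable group of smooth diffeomorphisms of the plane whose real Euler class is nonzero. Hence the Hirsch--Thurston vanishing theorem does not extend to amenable $C^1$ actions on $\R^{2n}$ for any $n$, which answers a question of Nariman. We also show that every closed oriented surface other than the sphere is modeled on this action. This gives closed manifolds modeled on $\R^{2n}$ with solvable holonomy and nonzero Euler characteristic.
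\end{abstract}

\maketitle

\section{Introduction}

When a discrete group $H$ acts on $\R^m$ by orientation-preserving $C^1$ diffeomorphisms, the tangent bundle is an equivariant vector bundle. Its equivariant Euler class
\[ e(H) \in H^m_H(\R^m;\Z) \cong H^m(BH;\Z) \]
is called the Euler class of the action. It is the universal Euler class for flat $\R^m$-bundles with holonomy in $H$.

If the action is linear and $H$ is amenable, this class vanishes with real coefficients. More generally, Hirsch--Thurston \cite{HT} proved that a flat sphere bundle with amenable holonomy has zero real Euler class. They deduced that a closed affine manifold with amenable holonomy has zero Euler characteristic. Their argument needs an invariant probability measure, and therefore a compact fiber. For the fiber $\R^2$, regularity matters. The group $\Z^2$ acts by homeomorphisms with any prescribed Euler class, but Calegari \cite{Cal} proved that the class vanishes for every $C^1$ action of $\Z^2$. In view of these results, Nariman asks in \cite[\S 3.6]{NY} whether the Euler class vanishes for every $C^1$ action of an amenable group on $\R^{2n}$.

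We show that the answer is no for every $n\geq 1$, even for smooth actions of solvable groups. Our results are collected in the two theorems below. The first concerns flat bundles. The second shows that the consequence for affine manifolds has no nonlinear analogue either. Here a $(\Gamma,\R^m)$-structure on a connected $m$-manifold $X$ means a homomorphism $\pi_1X\to\Gamma$ together with an equivariant immersion of the universal cover into $\R^m$.

\begin{thm}\label{thm:Euler}
There is a subgroup $\Gamma$ of $\Diff^\infty_+(\R^2)$, generated by four elements and solvable of derived length at most three, with the following properties.
\begin{enumerate}[leftmargin=*, label=(\Alph*)]
\item\label{item:surface} Over a closed oriented surface of genus at least two, every integer is the Euler number of a flat $\R^2$-bundle with holonomy in $\Gamma$.
\item\label{item:product} For every $n\geq 1$, the Euler class of the product action of $\Gamma^n$ on $\R^{2n}$ defines a surjection $H_{2n}(B\Gamma^n;\Z)\to\Z$. In particular, it is nonzero in real cohomology.
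\end{enumerate}
\end{thm}

\begin{thm}\label{thm:Structure}
A closed connected oriented surface has a $(\Gamma,\R^2)$-structure if and only if it is not the sphere. Consequently, for every $n\geq1$, some closed $2n$-manifold with Euler characteristic $(-2)^n$ has a $(\Gamma^n,\R^{2n})$-structure.
\end{thm}

The bound on the genus in \ref{item:surface} is sharp by Calegari's theorem.

Section \ref{sec:Group} defines $\Gamma$. We arrange round discs in the plane in a binary tree. The Dehn twists along their boundaries commute, and they are normalized by a dilation and by a product of half twists. In Section \ref{sec:Euler} we identify lifts of products of twists with integer-valued functions on the tree. Theorem \ref{thm:Euler} then reduces to one identity, which writes the constant function $1$ as a coboundary. Section \ref{sec:Structures} uses the same identity to assemble a surface of genus two from a four-holed sphere and two annuli. In Section \ref{sec:Other} we conclude that amenability imposes no relation on real characteristic classes of degree at most $m$ for actions on $\R^m$, and we say what is left open. Appendix \ref{sec:Background} reviews the standard facts on characteristic classes of actions that are used throughout.

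The closest earlier work is in \cite{Cal}. The continuous actions of $\Z^2$ given there come from an example of Bestvina, which combines a dilation with twists along a bi-infinite family of concentric circles. Calegari obtains smooth surface group actions with arbitrary Euler number by keeping only the outer half of the twists. The commutator with the dilation is then a single twist, which he cancels by a second commutator. We use both of these ideas. What is new is a way to perform the cancellation while all the twisting annuli, and all their images under the group, remain disjoint or equal. This is what makes the group solvable.

In higher dimensions, Fournier-Facio--Monod--Nariman \cite{FMN} showed that the Euler class of actions on $\R^{2n}$ is unbounded. That does not decide the question, since the Euler class of flat $S^3$-bundles is unbounded \cite{MN} and still vanishes for amenable holonomy. For sphere bundles, weaker forms of boundedness were recently established by Maruyama \cite{Mar}. Corollary \ref{cor:Weak} shows that weak boundedness fails for Euclidean fibers.

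\section{The twist group}\label{sec:Group}

We identify $\R^2$ with $\CC$, and we write $[x,y]=xyx^{-1}y^{-1}$.

\subsection{A tree of discs}
Let $D$ be the closed round disc with center $z_0$ and radius $R$, and put $\lambda_D(z)=z_0+Rz$. The \textit{children} of $D$ are the two discs with centers $z_0\pm R/2$ and radius $R/4$. Its \textit{descendants} are $D$, its children, their children, and so on. The \textit{core} and the \textit{collar} of $D$ are
\[ K_D=\lambda_D\{|z|\leq 7/8\}, \qquad C_D=\lambda_D\{7/8\leq|z|\leq 1\}. \]
The children are disjoint and lie in the interior of the core. Removing their interiors from $K_D$ leaves a pair of pants, which we denote by $P_D$.

Let $D_0$ be the disc with center $2/3$ and radius $1$, and define
\[ a(z)=4z, \qquad D_k=a^k(D_0) \quad (k\in\Z). \]
The disc $D_{-1}$ has center $1/6=2/3-1/2$ and radius $1/4$, so it is a child of $D_0$. Hence $D_k$ is a child of $D_{k+1}$ for every $k$, and we write $D'_k$ for the other child. Since $0$ is an interior point of $D_0$, the interiors of the $D_k$ exhaust $\CC$.

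\begin{defn}
Let $\cT$ be the set of all descendants of the discs $D_k$. A disc $D\in\cT$ of radius $4^k$ has \textit{level} $k$. It is a child of a unique disc in $\cT$, its \textit{parent} $\wh D$.
\end{defn}

Joining each disc to its parent makes $\cT$ a connected tree. Any two discs in $\cT$ are nested or disjoint, and distinct discs have disjoint collars. The only collars that meet $D_N$ are those of its descendants. Therefore, for each $k$, the collars of level at least $k$ form a locally finite family in $\CC$, and so do the discs of level exactly $k$.

\subsection{Twists}
Fix a smooth function $\psi\colon[0,\infty)\to[0,1]$ that equals $1$ on a neighborhood of $[0,7/8]$ and equals $0$ on a neighborhood of $[1,\infty)$. For a disc $D$ and $t\in\R$, define a diffeomorphism $h_D^t$ of $\CC$ by
\[ h_D^t(\lambda_D(z))=\lambda_D\big(e^{2\pi i t\psi(|z|)}z\big). \]
This is a flow, supported in the interior of $D$, which rotates the core rigidly by the angle $2\pi t$. The Dehn twist $\tau_D=h_D^1$ is supported in the interior of $C_D$. If a diffeomorphism $g$ of $\CC$ agrees on $D$ with an orientation-preserving similarity, then
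\begin{equation}\label{eq:Natural}
g\,h_D^t\,g^{-1}=h^t_{g(D)}.
\end{equation}

\begin{defn}
Let $M$ be the additive group of functions $\rho\colon\cT\to\Z$ such that $\rho(D)=\rho(\wh D)$ for all $D$ below some level, which may depend on $\rho$. For $\rho\in M$, set
\[ \tau(\rho)=\prod_{D\in\cT}\tau_D^{\,\rho(D)-\rho(\wh D)}. \]
\end{defn}

The nontrivial factors have disjoint supports, and these supports are locally finite. Thus $\tau(\rho)$ is a smooth diffeomorphism of $\CC$, and $\tau\colon M\to\Diff^\infty_+(\CC)$ is a homomorphism. It sends constant functions to the identity. We denote its image by $A$. The group $A$ is abelian, and it acts trivially on a neighborhood of each pair of pants $P_D$.

We need one more diffeomorphism. Let
\[ s=\prod_{D \text{ of level }0}h_D^{1/2} \]
be the simultaneous half twist of all discs of level $0$.

\begin{lemma}\label{lem:Normalize}
Let $g$ be $a$ or $s$. Then $g$ permutes $\cT$ and preserves the parent relation, and $g(P_D)=P_{g(D)}$ for all $D$. The formula $(g\rho)(D)=\rho(g^{-1}D)$ defines an automorphism of $M$, and
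\[ g\,\tau(\rho)\,g^{-1}=\tau(g\rho). \]
\end{lemma}

\begin{proof}
The dilation $a$ sends children to children and $D_k$ to $D_{k+1}$. It therefore permutes $\cT$, raising levels by one, and $a(P_D)=P_{a(D)}$. By \eqref{eq:Natural}, $a\tau_Da^{-1}=\tau_{a(D)}$.

For $s$ there are three cases. If $D$ has positive level, then $s$ preserves $D$ and is the identity on $C_D\cup P_D$, so it commutes with $\tau_D$. If $D$ has level $0$, then $s$ agrees with $h_D^{1/2}$ on $D$. It commutes with $\tau_D$ and acts on $K_D$ as the reflection through the center, which preserves $P_D$. If $D$ has negative level, then $D$ lies in the core of a disc $E$ of level $0$. Reflection through the center of $E$ sends children to children, so it permutes the descendants of $E$ together with their pants, and \eqref{eq:Natural} applies.

In all cases $g\tau_Dg^{-1}=\tau_{g(D)}$, and $g$ shifts levels by a constant. The last two assertions follow.
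\end{proof}

Note that $s$ interchanges $D_{-1}$ and $D'_{-1}$, and that $s^2$ acts trivially on $\cT$.

\begin{prop}\label{prop:Solvable}
The group $G$ generated by $a$, $s$ and $A$ is solvable of derived length at most three.
\end{prop}

\begin{proof}
By Lemma \ref{lem:Normalize}, $A$ is an abelian normal subgroup of $G$. The element $s_k=a^ksa^{-k}$ is the product of the half twists $h_D^{1/2}$ over the discs of level $k$. If $j<k$, then $s_k$ permutes the discs of level $j$, and it is a rigid motion on each of them. By \eqref{eq:Natural}, $s_ks_js_k^{-1}=s_j$. Hence the images of the $s_k$ generate an abelian normal subgroup of $G/A$. The quotient by this subgroup is generated by the image of $a$.
\end{proof}

\subsection{The group $\Gamma$}
Every disc in $\cT$ falls under exactly one of the three cases below. Define $\beta,\gamma\in M$ by
\[
\beta(D)=\begin{cases} k+2 & D=D_k,\ k\geq 0,\\ k+4 & D\subseteq D'_k,\ k\geq -1,\\ 1 & D\subseteq D_{-1},\end{cases}
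\qquad
\gamma(D)=\begin{cases}1 & D\subseteq D_{-1},\\ 0&\text{otherwise}.\end{cases}
\]
The corresponding diffeomorphisms are
\begin{equation}\label{eq:bc}
b=\tau(\beta)=\prod_{k\geq-1}\tau_{D_k}^{-1}\,\tau_{D'_k}, \qquad c=\tau(\gamma)=\tau_{D_{-1}}.
\end{equation}

\begin{defn}
Let $\Gamma$ be the subgroup of $G$ generated by $a$, $b$, $c$ and $s$.
\end{defn}

Both main theorems rest on the following identity.

\begin{lemma}\label{lem:Identity}
In the group $M$,
\[ (\beta-a\beta)+(\gamma-s\gamma)=1. \]
\end{lemma}

\begin{proof}
The function $s\gamma$ is the indicator function of the discs contained in $D'_{-1}$. The map $a^{-1}$ sends $D_k$ to $D_{k-1}$ and $D'_k$ to $D'_{k-1}$, and $D'_{-2}\subseteq D_{-1}$. This gives the values in the table.
\[
\begin{array}{l|cccc}
 & \beta & a\beta & \gamma & s\gamma\\ \hline
D=D_k,\ k\geq0 & k+2 & k+1 & 0&0\\
D\subseteq D'_k,\ k\geq 0 & k+4 & k+3 &0&0\\
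D\subseteq D'_{-1} & 3&1&0&1\\
D\subseteq D_{-1} & 1&1&1&0
\end{array}
\]
In each row the alternating sum is $1$.
\end{proof}

\section{Euler numbers}\label{sec:Euler}

\subsection{Lifting the twists}
An orientation-preserving diffeomorphism $g$ of $\CC$ acts by its derivative on the space $\CC\times\R/\Z$ of tangent rays. A \textit{lift} of $g$ is a lift of this map to $\CC\times\R$. Any two lifts of $g$ differ by a power of the deck transformation
\[ \zeta(z,\theta)=(z,\theta+1), \]
and $\zeta$ commutes with all lifts.

\begin{prop}\label{prop:Lift}
For each $\rho\in M$, there is a unique lift $\wt\tau(\rho)$ of $\tau(\rho)$ that agrees with $\zeta^{\rho(D)}$ over $P_D$ for every $D\in\cT$. These lifts satisfy the following.
\begin{enumerate}[leftmargin=*]
\item\label{item:hom} The map $\wt\tau$ is a homomorphism, and $\wt\tau(1)=\zeta$.
\item\label{item:conj} If $g$ is $a$ or $s$, and $\wt g$ is any lift of $g$, then $\wt g\,\wt\tau(\rho)\,\wt g^{-1}=\wt\tau(g\rho)$.
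\end{enumerate}
\end{prop}

\begin{proof}
First lift the flow $h_D^t$ continuously in $t$, starting from the identity. The lift is the identity over $\partial D$, and over $K_D$ it adds $t$ to the coordinate $\theta$. Hence, for $n\in\Z$, one lift of $\tau_D^n$ is the identity over $\partial D$ and is $\zeta^n$ over $\partial K_D$.

Now choose any lift $f$ of $\tau(\rho)$. Since $\tau(\rho)$ is the identity near the connected set $P_D$, the lift $f$ agrees there with $\zeta^{\sigma(D)}$ for some integer $\sigma(D)$. Over the connected set $C_D$, the map $f$ is a lift of $\tau_D^n$ with $n=\rho(D)-\rho(\wh D)$. Because $\partial K_D\subset P_D$ and $\partial D\subset P_{\wh D}$, the first paragraph gives
\[ \sigma(D)-\sigma(\wh D)=\rho(D)-\rho(\wh D). \]
The tree is connected, so $\rho-\sigma$ is a constant $k$. Then $\zeta^kf$ is the required lift, and no other lift has the required property.

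Part \eqref{item:hom} follows from uniqueness. For part \eqref{item:conj}, Lemma \ref{lem:Normalize} shows that the left side is a lift of $\tau(g\rho)$. Over $P_D=g(P_{g^{-1}D})$ it agrees with
\[ \wt g\,\zeta^{\rho(g^{-1}D)}\,\wt g^{-1}=\zeta^{(g\rho)(D)}, \]
so uniqueness applies again.
\end{proof}

\subsection{Flat bundles}

\begin{proof}[Proof of Theorem \ref{thm:Euler}]
By Proposition \ref{prop:Solvable}, $\Gamma$ is solvable of derived length at most three. Choose lifts $\wt a$ and $\wt s$, and let $k\in\Z$. Proposition \ref{prop:Lift} and Lemma \ref{lem:Identity} give
\begin{equation}\label{eq:Relation}
[\wt\tau(k\beta),\wt a]\,[\wt\tau(k\gamma),\wt s]
=\wt\tau\big(k(\beta-a\beta)+k(\gamma-s\gamma)\big)=\zeta^k.
\end{equation}
Projecting to the plane, we obtain $[b^k,a][c^k,s]=1$.

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq2$, with standard generators $x_1,y_1,\dots,x_g,y_g$ for its fundamental group. Define $\phi_k\colon\pi_1\Sigma_g\to\Gamma$ by
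\[ (x_1,y_1,x_2,y_2)\longmapsto(b^k,a,c^k,s), \]
sending the remaining generators to $1$. By \eqref{eq:Relation} and Lemma \ref{lem:Commutators}, the associated flat bundle has Euler number $\pm k$, with a sign that does not depend on $k$. This proves \ref{item:surface}.

In particular, there is a class $u\in H_2(B\Gamma;\Z)$ with $\langle e(\Gamma),u\rangle=1$. By the product formula \eqref{eq:Product},
\[ \langle e(\Gamma^n),u\times\dots\times u\rangle=1, \]
which proves \ref{item:product}.
\end{proof}

A real cohomology class of a group $H$ is \textit{weakly bounded} if it is killed by the coefficient map $\R\to\ell^\infty(H)$. Bounded classes have this property, so the next statement strengthens the unboundedness results of \cite{Cal,FMN} for the Euler class.

\begin{cor}\label{cor:Weak}
For $n\geq1$, the real Euler class of the discrete group $\Diff^\infty_+(\R^{2n})$ is not weakly bounded.
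\end{cor}

\begin{proof}
Weak boundedness passes to subgroups, by restricting both cochains and bounded functions. The group $\Gamma^n$ is amenable, and an invariant mean is an equivariant left inverse of $\R\to\ell^\infty(\Gamma^n)$. Hence the only weakly bounded class of $\Gamma^n$ is zero. Now apply Theorem \ref{thm:Euler}\ref{item:product}.
\end{proof}

\section{Geometric structures}\label{sec:Structures}

An element of $\Gamma$ is not determined by its germ at a point. For this reason we include the holonomy in the data of a structure, rather than working with an atlas alone.

\begin{defn}
Let a discrete group $H$ act on $\R^m$ by orientation-preserving diffeomorphisms, and let $X$ be an oriented $m$-manifold, possibly with boundary. An \textit{$(H,\R^m)$-structure} on $X$ is a principal $H$-bundle $E\to X$, with $H$ acting on the left, together with an equivariant orientation-preserving immersion $F\colon E\to\R^m$.
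\end{defn}

Suppose $X$ is connected, with universal cover $\wt X$. A homomorphism $\eta\colon\pi_1X\to H$ and an $\eta$-equivariant orientation-preserving immersion $f\colon\wt X\to\R^m$ determine the structure
\begin{equation}\label{eq:Develop}
E=(H\times\wt X)\big/\big((h,\alpha x)\sim(h\eta(\alpha),x)\big), \qquad F[h,x]=h\,f(x),
\end{equation}
and every structure has this form. We call $\eta$ the \textit{holonomy} and $f$ the \textit{developing map}. The derivative of $F$ identifies $TX$ with a pullback of the equivariant tangent bundle of $\R^m$. Thus, for closed $X$,
\begin{equation}\label{eq:Chi}
\langle \eta^*e(H),[X]\rangle=\chi(X).
\end{equation}

\subsection{Local models}
We use two kinds of pieces. The first kind also describes the seams along which they are glued.

\begin{example}\label{ex:Cover}
Let $U\subset\CC$ be a connected subsurface on which $A$ acts trivially, and let $W\to U$ be a connected covering. The projection $\wt W\to U$ is equivariant for \textit{every} homomorphism $\eta\colon H_1(W;\Z)\to A\cap\Gamma$. Hence each such $\eta$ is the holonomy of a $(\Gamma,\R^2)$-structure on $W$.

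As a special case, let $S$ be one of the circles $\partial D$ or $\partial K_D$ with $D\in\cT$. Let $U$ be a thin annular neighborhood of $S$, and let $W$ be its connected $j$-fold cover. We write $N(S,j,g)$ for the structure whose holonomy around the counterclockwise generator is $g\in A\cap\Gamma$. The circle over $S$ divides $N(S,j,g)$ into an \textit{inner half} and an \textit{outer half}.
\end{example}

\begin{lemma}\label{lem:Seam}
Suppose that $q\in\Gamma$ carries one such circle $S$ to another. After the neighborhoods are shrunk, $q$ induces an isomorphism
\[ N(S,j,g)\cong N(q(S),j,qgq^{-1}) \]
that preserves inner and outer halves.
\end{lemma}

\begin{proof}
Lift $q\colon U\to q(U)$ to a map $\bar q$ of universal covers. Since $q$ is an orientation-preserving diffeomorphism of the plane, it preserves the inside of the circle and the counterclockwise direction. In particular, $\bar q$ intertwines the counterclockwise deck transformations. In the notation of \eqref{eq:Develop}, the map $[h,x]\mapsto[hq^{-1},\bar q(x)]$ is therefore well defined. It is an isomorphism of principal bundles, and it commutes with the maps $F$.
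\end{proof}

The second kind of piece uses a Dehn twist to change the number of sheets.

\begin{example}\label{ex:Annulus}
Let $D\in\cT$, and suppose that $g\in A\cap\Gamma$ agrees with $\tau_D^{-1}$ on $C_D$. Define $f\colon[7/8,1]\times\R\to C_D$ by
\[ f(r,\varphi)=\lambda_D\big(r\,e^{2\pi i\varphi(2-\psi(r))}\big). \]
In polar coordinates the Jacobian matrix of $f$ is triangular, with diagonal entries $1$ and $2\pi(2-\psi(r))>0$. So $f$ is an orientation-preserving immersion. Moreover,
\[ f(r,\varphi+1)=\tau_D^{-1}f(r,\varphi)=g\,f(r,\varphi). \]
Thus $f$ is the developing map of a structure with holonomy $g$ on the annulus $[7/8,1]\times\R/\Z$. We denote it by $Y(D,g)$.

Near $r=1$ we have $\psi=0$, and $Y(D,g)$ is the inner half of $N(\partial D,2,g)$. Near $r=7/8$ we have $\psi=1$, and $Y(D,g)$ is the outer half of $N(\partial K_D,1,g)$.
\end{example}

\subsection{A surface of genus two}

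\begin{prop}\label{prop:GenusTwo}
The closed oriented surface of genus two has a $(\Gamma,\R^2)$-structure.
\end{prop}

\begin{proof}
Put $a'=sas^{-1}$ and $b'=sbs^{-1}=\tau(s\beta)$. Add the identity of Lemma \ref{lem:Identity} to its image under $s$. Since $s^2$ acts trivially on $M$, the terms in $\gamma$ cancel, leaving
\[ \beta+s\beta-a\beta-sa\beta=2. \]
Applying $\tau$ gives the relation
\begin{equation}\label{eq:FourHoles}
b\,b'=(aba^{-1})\,(a'b'a'^{-1})
\end{equation}
in the abelian group $A\cap\Gamma$.

Let $W\to P_{D_0}$ be the double cover that is nontrivial over both inner boundary circles $\partial D_{-1}$ and $\partial D'_{-1}$. It is connected, and it is trivial over the outer circle $\partial K_{D_0}$. Hence $W$ has four boundary circles: $I$ over $\partial D_{-1}$, $I'$ over $\partial D'_{-1}$, and $O$ and $O'$ over $\partial K_{D_0}$. Since $\chi(W)=-2$, it is a four-holed sphere. Orient these circles so that their projections run counterclockwise. Then $H_1(W;\Z)$ is generated by their classes, subject only to the relation $I+I'=O+O'$. By \eqref{eq:FourHoles}, there is a homomorphism $\eta\colon H_1(W;\Z)\to A\cap\Gamma$ with
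\[ \eta(I)=b,\quad \eta(I')=b',\quad \eta(O)=aba^{-1},\quad \eta(O')=a'b'a'^{-1}. \]
Give $W$ the structure of Example \ref{ex:Cover} with this holonomy. Near the boundary it has the following form.
\[
\begin{array}{ll}
I: & \text{the outer half of } N(\partial D_{-1},2,b)\\
I': & \text{the outer half of } N(\partial D'_{-1},2,b')\\
O: & \text{the inner half of } N(\partial K_{D_0},1,aba^{-1})\\
O': & \text{the inner half of } N(\partial K_{D_0},1,a'b'a'^{-1})
\end{array}
\]

By \eqref{eq:bc}, $b$ agrees with $\tau_{D_{-1}}^{-1}$ on the collar of $D_{-1}$. Conjugating by $s$ shows that $b'$ agrees with $\tau_{D'_{-1}}^{-1}$ on the collar of $D'_{-1}$. Hence the annuli $Y(D_{-1},b)$ and $Y(D'_{-1},b')$ of Example \ref{ex:Annulus} are defined. Their ends $r=1$ supply the missing halves at $I$ and $I'$, and we glue them there. Their free ends are the outer halves of
\[ N(\partial K_{D_{-1}},1,b) \quad\text{and}\quad N(\partial K_{D'_{-1}},1,b'). \]

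The map $a$ carries $K_{D_{-1}}$ to $K_{D_0}$, and $a'$ carries $K_{D'_{-1}}$ to $K_{D_0}$. By Lemma \ref{lem:Seam}, the two free ends are isomorphic to the missing halves at $O$ and $O'$, respectively. We glue them there.

Each of the four seams now has a neighborhood equal to a full model $N(S,j,g)$. The principal bundles and the immersions therefore fit together smoothly. The result is a $(\Gamma,\R^2)$-structure on a closed connected surface, oriented by the immersion. This surface is obtained from $W$ by attaching two annuli, so its Euler characteristic is $-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Structure}]
Structures pull back along coverings, and every closed oriented surface of genus at least two covers the surface $\Sigma_2$ of Proposition \ref{prop:GenusTwo}. The torus has the structure $(\CC\setminus\{0\})/\langle a\rangle$. The sphere has none, because it is simply connected and does not immerse in the plane. Finally, the product of $n$ copies of $\Sigma_2$ has a $(\Gamma^n,\R^{2n})$-structure, and its Euler characteristic is $(-2)^n$.
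\end{proof}

\begin{rem}
Together with \eqref{eq:Chi}, this gives a second proof that $e(\Gamma^n)$ has infinite order. It does not use the lifts of Section \ref{sec:Euler}.
\end{rem}

\section{Other classes and other groups}\label{sec:Other}

\subsection{Pontryagin classes}
In low degrees the Pontryagin classes are easier to realize than the Euler class, since they do not vanish in the presence of a trivial summand. The standard Poincar\'e line bundle suffices.

\begin{example}\label{ex:Poincare}
Let $\Z^d\times\Z^d$ act on $\R^d\times\CC$ by
\[ (k,l)\cdot(y,w)=(y+k,\,e^{2\pi i\langle l,y\rangle}w). \]
The equivariant map $(x,x')\mapsto(x,0)$ from $\R^d\times\R^d$ defines a section of the flat bundle over the torus $T^{2d}$. Along this section, the vertical tangent bundle is the sum of a trivial bundle and a complex line bundle $L$. Sections of $L$ are functions with
\[ w(x+k,x'+l)=e^{2\pi i\langle l,x\rangle}w(x,x'). \]
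The operator $d-2\pi i\sum x'_j\,dx_j$ is a connection on $L$, and its curvature is $2\pi i\sum dx_j\wedge dx'_j$. By Chern--Weil theory, $c_1(L)^d\neq0$.
\end{example}

\begin{cor}\label{cor:All}
Let $m\geq2$. Every nonzero class in $H^i(BSO(m);\R)$ with $i\leq m$ is nonzero for some smooth action of a finitely generated solvable group on $\R^m$.
\end{cor}

\begin{proof}
We may assume $i>0$. Write the class as $P+te$, where $P$ is a polynomial in the Pontryagin classes and $t\in\R$, with $t=0$ unless $i=m$ is even. If $P=0$, use Theorem \ref{thm:Euler}.

Otherwise $i=4j$, and we write $P=\sum_I t_I\mu_I$. Here $I$ runs over the partitions of $j$, and $\mu_I$ is the monomial symmetric function in the Pontryagin roots \cite[\S 16]{MS}. Choose $J=(j_1,\dots,j_r)$ with $t_J\neq0$. Take the product of the actions in Example \ref{ex:Poincare} for $d=2j_1,\dots,2j_r$. This uses $2j+2r\leq m$ coordinates, and we let the group act trivially on the others.

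On $T^{4j}=\prod_\nu T^{4j_\nu}$ the Pontryagin roots are the classes $c_1(L_\nu)^2$. The $j_\nu$-th power of such a root is nonzero, and its higher powers vanish. Hence $\mu_I$ is nonzero on $T^{4j}$ exactly when $I=J$. The Euler class vanishes, since there is a trivial summand. So the given class pulls back to $t_J\mu_J\neq0$.
\end{proof}

\subsection{Growth}
The branching of $\cT$ forces $\Gamma$ to have exponential growth. The next proposition shows that this cannot be avoided in any amenable example that contains a dilation.

\begin{prop}\label{prop:Growth}
Let an amenable group $H$ act on $\R^m$ by orientation-preserving $C^1$ diffeomorphisms. Suppose that the powers of some $h\in H$ converge to a constant map, uniformly on compact sets. If the real Euler class is nonzero, then $H$ contains a free semigroup on two generators.
\end{prop}

\begin{proof}
Let $p$ be the value of the limit. If all of $H$ fixed $p$, then $e(H)$ would be the Euler class of the linear action on $T_p\R^m$. Its real class would then vanish, by the Hirsch--Thurston theorem applied to the sphere of rays. Hence $g(p)\neq p$ for some $g\in H$.

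Choose a closed ball $B$ with $p$ and $g(p)$ in its interior. For large $k$, the elements $h^k$ and $gh^kg^{-1}$ map $B$ into disjoint subsets of $B$. By the ping-pong lemma, they generate a free semigroup.
\end{proof}

\begin{rem}
We do not know whether an example exists with a finitely presented amenable group. We also do not know whether Calegari's vanishing theorem for $\Z^2$ extends to abelian groups acting on $\R^{2n}$ when $n\geq2$. By Proposition \ref{prop:Growth}, an abelian example could not contain a dilation.
\end{rem}

\appendix

\section{Characteristic classes of actions}\label{sec:Background}

The material here is standard. See \cite{MS} for characteristic classes, and see \cite{Mil,Woo,Cal} for the computation of Euler numbers by commutators.

\subsection{The equivariant tangent bundle}
Let a discrete group $H$ act on $\R^m$ by orientation-preserving $C^1$ diffeomorphisms. The Borel construction gives an oriented vector bundle
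\[ V=EH\times_H T\R^m\longrightarrow EH\times_H\R^m. \]
Since $\R^m$ is contractible, the projection $EH\times_H\R^m\to BH$ is a homotopy equivalence. We regard the characteristic classes of $V$ as classes on $BH$, and $e(H)$ denotes the Euler class.

A homomorphism $\phi\colon\pi_1X\to H$ defines the flat bundle $\wt X\times_{\pi_1X}\R^m\to X$. This bundle has a section, unique up to homotopy, and $\phi^*e(H)$ is the Euler class of the vertical tangent bundle along the section. For a product of actions, $V$ is the external direct sum, so
\begin{equation}\label{eq:Product}
e(H_1\times H_2)=e(H_1)\times e(H_2).
\end{equation}

\subsection{Surfaces}
We use lifts to $\CC\times\R$ and the deck transformation $\zeta$, as in Section \ref{sec:Euler}.

\begin{lemma}\label{lem:Commutators}
Let $\Sigma$ be a closed oriented surface of positive genus, with standard generators $x_i,y_i$, and let $\phi\colon\pi_1\Sigma\to\Diff^1_+(\CC)$ be a homomorphism. Choose lifts $\wt x_i,\wt y_i$ of $\phi(x_i),\phi(y_i)$, and write
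\[ \prod_i[\wt x_i,\wt y_i]=\zeta^k. \]
Then the Euler number of the flat bundle is $\pm k$, where the sign depends only on orientation conventions.
\end{lemma}

\begin{proof}
Let $Z\to\Sigma$ be the circle bundle of vertical tangent rays along a section, and let $n$ be its Euler number. By van Kampen's theorem, in $\pi_1Z$ the product of the commutators of any preimages of the $x_i$ and $y_i$ is the $(\pm n)$-th power of the fiber class.

The inclusion of $Z$ into $\wt\Sigma\times_{\pi_1\Sigma}(\CC\times\R/\Z)$ is a homotopy equivalence over $\Sigma$. The latter space has universal cover $\wt\Sigma\times\CC\times\R$. Its deck group consists of the pairs $(\alpha,f)$ with $\alpha\in\pi_1\Sigma$ and $f$ a lift of $\phi(\alpha)$, and the fiber class is $(1,\zeta)$. Comparing the two descriptions gives $k=\pm n$.
\end{proof}

\end{document}
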